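\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\wt{{\rm wt}}

\title{On three-user channels and the computability of their capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that no algorithm approximates the capacity region of a discrete memoryless broadcast channel with three receivers and two degraded message sets. The same holds for the sum capacity of the three-user interference channel. Hence neither problem has a computable single-letter solution. For degraded message sets the number three is best possible, by a theorem of K\"orner and Marton.

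We construct erasure channels whose nearly optimal inputs are described by permutations of the time axis. An amplification argument forces these permutations to satisfy prescribed relations. This reduces the theorem to the undecidability result behind the refutation of the Aldous--Lyons conjecture.
\end{abstract}

\noindent{\sc Keywords:} broadcast channels, interference channels, tensor powers, Shearer's inequality, subgroup tests.

\section{Introduction}

Take a memoryless channel with input $X$ and output $Y$, both on finite alphabets. By Shannon's theorem its capacity is
\begin{equation}\label{eq:shannon}
\max_{P_X} I(X;Y).
\end{equation}
Now give the channel a second output $Z$. Send a message of rate $R_0$ to both receivers, and a message of rate $R_1$ to the receiver $Y$ alone. K\"orner and Marton~\cite{KM} proved that $(R_0,R_1)$ is achievable if and only if
\begin{equation}\label{eq:KM}
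R_0\le I(U;Z),\qquad R_1\le I(X;Y|U),\qquad R_0+R_1\le I(X;Y)
\end{equation}
for some pair $(U,X)$, where the range of $U$ is bounded in terms of that of $X$.

Although capacity is defined through codes of unbounded length, (\ref{eq:shannon}) and (\ref{eq:KM}) involve one use of the channel, and so they can be evaluated to any accuracy. Finding such a \emph{computable characterization} for other networks is the basic problem of multi-user information theory; see Csisz\'ar and K\"orner~\cite{CK} and K\"orner~\cite{K}. The next case after (\ref{eq:KM}) has three receivers $Y_1,Y_2,Y_3$. The message of rate $R_0$ goes to all of them, and the message of rate $R_1$ goes to $Y_1$ and $Y_2$. Determining this region is a well-known open problem~\cite[Chapter~8]{EK}. We show that it has no solution of the desired kind.

\begin{theorem}\label{thm:BC}
There is no algorithm which, given a three-receiver discrete memoryless broadcast channel with rational transition probabilities and a rational $\epsilon>0$, computes the maximum of $R_0+R_1/2$ over the above capacity region to within $\epsilon$. This remains true when $Y_1$ and $Y_2$ are deterministic functions of the input.
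\end{theorem}

In an interference channel each sender has an independent message for its own receiver.

\begin{theorem}\label{thm:IC}
There is no algorithm which, given a three-user discrete memoryless interference channel with rational transition probabilities and a rational $\epsilon>0$, computes its sum capacity to within $\epsilon$. This remains true when only one sender causes interference.
\end{theorem}

These theorems exclude every formula that optimizes finitely many mutual informations over auxiliary variables of computably bounded range.

Our method loosely resembles Hatami's proof of H\"older type inequalities for generalized Gowers norms~\cite[Section~2.1]{H}. There convexity bounds a weighted average of many terms, and tensor powers then isolate the terms one at a time. We use amplification twice. In Section~\ref{sec:structure}, concavity of entropy bounds a weighted average of joint entropies, and raising some of the weights to the $m$-th power isolates the terms that encode relations between permutations. In Section~\ref{sec:capacity} we attach the $N$-th tensor power of a bit to the input. A change of order $1/N$ in the channel then adds a prescribed linear term to the capacity, while its other effects vanish.

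\subsection{Notation and definitions}

Logarithms are in base $2$, $h$ is the binary entropy function, and all random variables take finitely many values. A \emph{$t$-random set} contains each index independently with probability $t$, independently of everything else. Entropies that involve such a set are always conditioned on it. We write $A_S$ for the restriction of a vector $A$ to $S$, and $(A\circ\sigma)_i=A_{\sigma(i)}$. The following consequences of subadditivity will be used without comment, also in conditional form.

\begin{observation}
A binary vector of length $O(n)$ and expected weight $o(n)$ has entropy $o(n)$. If $A\in\F_2^N$ has entropy at least $N-\Delta$, then its image under a linear map of rank $r$ has entropy at least $r-\Delta$.
\end{observation}

We need two standard coding theorems~\cite{EK}. The first is the superposition bound: in the setting of Theorem~\ref{thm:BC}, a nonnegative pair $(R_0,R_1)$ lies in the capacity region if for some $(U,X)$,
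\begin{equation}\label{eq:super}
R_0\le I(U;Y_3),\quad R_1\le I(X;Y_k|U),\quad R_0+R_1\le I(X;Y_k)\qquad(k=1,2).
\end{equation}
It may be applied to blocks of $n$ letters. The second is Ahlswede's formula~\cite{A}: the sum capacity of an interference channel is
\begin{equation}\label{eq:ahlswede}
\sup\ \frac1n\sum_k I(X_k^n;Y_k^n),
\end{equation}
where the supremum is over $n$ and independent input blocks $X_k^n$.

\subsection{Capacity and undecidability}

Nair and El Gamal~\cite{NE} solved several classes of three-receiver channels. Nair and Yazdanpanah~\cite{NY} used a product of erasure channels to show that (\ref{eq:super}) is not always tight. Nair, Xia and Yazdanpanah~\cite{NXY} showed that the Han--Kobayashi bound for interference channels is not always tight. Each of these two counterexamples rules out one particular formula.

Capacity is known to be uncomputable for channels with memory~\cite{EP}. For noiseless networks, Li~\cite{L} proved that exact solvability is undecidable, and related results on entropy functions are due to K\"uhne and Yashfe~\cite{KY} and Yashfe~\cite{Y}. The latter results concern exact membership questions, and they do not exclude approximation. As far as we know, Theorems~\ref{thm:BC} and~\ref{thm:IC} give the first memoryless networks whose Shannon capacity cannot be approximated.

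Our source of undecidability is the following theorem of Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV} and Bowen, Chapman and Vidick~\cite{BCV}. Let $\mathcal W$ be a finite subset of a free group and $\mathcal D$ a family of subsets of $\mathcal W$. In an action of the group, call a point $i$ \emph{good} if $\{w\in\mathcal W: wi=i\}\in\mathcal D$.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:AL}
From a Turing machine one can compute a finitely generated free group and a pair $(\mathcal W,\mathcal D)$ with the following properties. If the machine halts, then in some action on a nonempty finite set all points are good. If it does not halt, then the proportion of good points is bounded away from $1$ over all such actions.
\end{theorem}

In those papers a \emph{subgroup test} is a distribution on finitely many conditions of this form. Taking their conjunction gives the statement above.

\subsection{Constructing permutation systems}

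We first restate Theorem~\ref{thm:AL} in a form that a channel can test.

\begin{definition}
A \emph{system} consists of
\begin{itemize}
\item finite sets $J$ of \emph{ports} and $\Theta$ of \emph{types};
\item for each $j\in J$, a finite set $L_j$ of \emph{labels}, maps $\alpha_j,\beta_j:\Theta\to L_j$, and a subset $\Theta_j\subseteq\Theta$;
\item finitely many \emph{relations}, each a sequence $(j_1,\dots,j_k)$ of $k\ge2$ distinct ports.
\end{itemize}
An \emph{assignment} on $[n]$ consists of types $\tau_1,\dots,\tau_n$ and permutations $\sigma_j$ of $[n]$, for $j\in J$. It is \emph{correct at $i$} if, for all ports and relations,
\begin{align}
&\beta_j(\tau_i)=\alpha_j(\tau_{\sigma_j(i)}),\label{eq:label}\\
&\tau_i\in\Theta_j\ \Longrightarrow\ \sigma_j(i)=i,\label{eq:loop}\\
&\sigma_{j_1}\cdots\sigma_{j_k}(i)=i.\label{eq:rel}
\end{align}
An \emph{exact solution} is an assignment that is correct everywhere. An \emph{approximate solution} is a sequence of assignments whose proportion of correct points tends to $1$.
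\end{definition}

The \emph{port graph} is the multigraph $(J,E)$ in which every relation contributes its own cycle of edges $(j_1,j_2),\dots,(j_k,j_1)$, each of weight $\wt(e)=1/k$. A set of edges is \emph{light} if its total weight is at most $1$, and \emph{heavy} otherwise. The system is \emph{separated} if
\begin{itemize}
\item every light set is either a forest or the cycle of a relation, and
\item no light path joins two distinct ports that both have more than one label.
\end{itemize}

\begin{lemma}\label{lem:system}
From a Turing machine one can compute a separated system that has an exact solution if the machine halts, and has no approximate solution otherwise.
\end{lemma}

\begin{proof}
Take $(\mathcal W,\mathcal D)$ from Theorem~\ref{thm:AL}. We may assume that $1\notin\mathcal W$ and $\mathcal D\ne\emptyset$. Let $\Sigma$ consist of the generators and their inverses, and write the elements of $\mathcal W$ as reduced strings over $\Sigma$. Add the strings $gg^{-1}$, for $g\in\Sigma$, to $\mathcal W$ and to every member of $\mathcal D$. Theorem~\ref{thm:AL} then holds for arbitrary families $(\sigma_g)_{g\in\Sigma}$ of permutations in place of actions. Indeed, if almost all points are good, then $\sigma_{g^{-1}}$ agrees with $\sigma_g^{-1}$ at almost all points. For $w=g_1\dots g_k$ write $\sigma_w=\sigma_{g_1}\cdots\sigma_{g_k}$.

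Let $\lambda$ be the largest length of a string in $\mathcal W$. A type is a map $\tau$ from the strings of length at most $\lambda$ to $[2|\mathcal W|+1]$ such that $\{w\in\mathcal W:\tau(w)=\tau(\emptyset)\}\in\mathcal D$. Each $g\in\Sigma$ is a port, with
\[
\alpha_g(\tau)=(\tau(w))_{|w|<\lambda},\qquad \beta_g(\tau)=(\tau(wg))_{|w|<\lambda}.
\]
For each $w=g_1\dots g_k\in\mathcal W$ add ports $[w],[w,1],\dots,[w,k]$, each with a single label, and the relations
\[
([w,r],g_r)\quad(1\le r\le k),\qquad ([w],[w,k],\dots,[w,1]).
\]
These imply $\sigma_{[w]}=\sigma_w$. Put $\Theta_{[w]}=\{\tau:\tau(w)=\tau(\emptyset)\}$, and let the other sets $\Theta_j$ be empty.

Every edge at a port of $\Sigma$ has weight $1/2$ and leads to a port $[w,r]$, which has no other neighbour in $\Sigma$. Deleting $\Sigma$ leaves disjoint cycles of relations. Hence the system is separated.

Suppose that all points of a finite action are good. The graph that joins $i$ to $\sigma_w(i)\ne i$, for $w\in\mathcal W$, has degree at most $2|\mathcal W|$. Choose a proper colouring $\chi$ with $2|\mathcal W|+1$ colours. Then $\tau_i(w)=\chi(\sigma_w(i))$ gives an exact solution.

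Conversely, in an approximate solution almost every $i$ satisfies $\tau_i(w)=\tau_{\sigma_w(i)}(\emptyset)$ and $\sigma_{[w]}(i)=\sigma_w(i)$ for all $w\in\mathcal W$. Together with (\ref{eq:loop}), this shows that $\sigma_w(i)=i$ if and only if $\tau_i(w)=\tau_i(\emptyset)$. So almost every point is good, and the machine halts.
\end{proof}

\section{Structure of nearly optimal inputs}\label{sec:structure}

Fix a separated system. Number the labels so that the sets $L_j$ partition $L=\{1,\dots,|L|\}$. Call a positive integer $m$ \emph{admissible} if all the numbers $m\,\wt(e)$ are integers, and put
\[
s_\ell=100^{-\ell},\qquad p_e=2^{-m\,\wt(e)},\qquad p_M=\prod_{e\in M}p_e\quad(M\subseteq E).
\]
We define a channel with input alphabet
\[
\mathcal X=\{(\tau,a,b)\in\Theta\times\F_2^J\times\F_2^J:\ a_j=b_j\text{ whenever }\tau\in\Theta_j\}.
\]
The output $Z$ always shows $\tau$. In addition it shows, independently,
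\begin{itemize}
\item each $a_j$ with probability $s_{\alpha_j(\tau)}$,
\item each $b_j$ with probability $s_{\beta_j(\tau)}$,
\item for each edge $e=(j,j')$, the bit $b_j+a_{j'}$ with probability $p_e$.
\end{itemize}
A bit that is not shown is replaced by an erasure symbol.

Write a random input block as $X^n=(\tau,A,B)$, and let $A^j,B^j\in\F_2^n$ be the bits at port $j$. The \emph{letter distribution} of $X^n$ is the law of $X_i$ for a uniform $i\in[n]$. For a variable $U$ such that $U\to X^n\to Z^n$ is a Markov chain, define
\[
\Psi(U,X^n)=\frac1n\left(\frac{H(A|U)+H(B|U)}4-I(X^n;Z^n|U)\right).
\]
Let $\varphi_m(P)$ be the largest limit of $\Psi$ along sequences of pairs $(U,X^n)$ whose letter distributions tend to $P$. This function is bounded and upper semicontinuous. Since $n\Psi$ is additive under independent products, $\varphi_m$ is concave, and we can make $n$ as large as we like by taking tensor powers.

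Next we define the value with which $\varphi_m$ will be compared. For $\ell\in L_j$ put $\nu_\ell=P(\alpha_j(\tau)=\ell)$. Call $P$ \emph{balanced} if also $\nu_\ell=P(\beta_j(\tau)=\ell)$ for all $j$ and $\ell\in L_j$. For $F,F'\subseteq L$ and $M\subseteq E$ let
\[
\mu_j=\sum_{\ell\in(F\cup F')\cap L_j}\nu_\ell,\qquad
r(F,F',M)=|J|-\sum_Q\Big(1-\max_{j\in Q}\mu_j\Big),
\]
where $Q$ runs over the components of $(J,M)$. Choose these sets at random: independently, $\ell$ is put in $F$ with probability $s_\ell$, in $F'$ with probability $s_\ell$, and $e$ is put in $M$ with probability $p_e$. Define
\[
v_m(P)=\E\,r(F,F',M),\qquad \rho_m=(|E|+1)\sum_{M\text{ heavy}}p_M,
\]
\[
f_m(P)=|J|/2-v_m(P)-\rho_m .
\]
Note that $\rho_m=o(2^{-m})$ as $m\to\infty$. The main result of this section is the following.

\begin{theorem}\label{thm:structure}
\begin{enumerate}
\item[(a)] If the system has an exact solution, then there is a balanced $P^*$ with the following property. If $X^n$ has independent letters with law $P^*$, then some function $U$ of $X^n$ satisfies, for every admissible $m$,
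\[
H(A|B,U)=0,\qquad H(A|U)=H(B|U)=|J|n-o(n),
\]
\[
I(X^n;Z^n|U)\le n\,(v_m(P^*)+\rho_m).
\]
\item[(b)] If the system has no approximate solution, then there is an admissible $m$ such that $\varphi_m(P)<f_m(P)$ for every balanced $P$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:proof}. It rests on two lemmas about erasures.

\subsection{A Shearer type inequality and its stability}

The first lemma is a standard form of Shearer's inequality~\cite{CGFS}.

\begin{lemma}\label{lem:shearer}
Let $B$ be a random vector, $W$ a random variable, and $T$ a $t$-random set. Then $H(B_T|W)$ is concave in $t$, with derivative $\sum_iH(B_i|B_{T\setminus\{i\}},W)$. In particular
\[
H(B_T,W)\ge tH(B,W)+(1-t)H(W).
\]
\end{lemma}

\begin{proof}
Give each index its own probability. The entropy is affine in each of these, and the partial derivatives are the terms of the stated sum. They do not increase when $T$ grows.
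\end{proof}

Let $A$ and $B$ each be uniform on $\F_2^n$, and let $S$ and $T$ be $s$-random and $t$-random. Two applications of Lemma~\ref{lem:shearer} give $H(A_S,B_T)\ge(s+t-st)n$. Equality holds if $B=A\circ\sigma+\gamma$ for a fixed permutation $\sigma$ and a fixed vector $\gamma$. The next lemma says that this is essentially the only way to come close.

By a \emph{sparse sample} of $(A,B)$ we mean a random set of coordinates of expected size $o(n)$, chosen independently of $(A,B)$, together with the values of $(A,B)$ there.

\begin{lemma}\label{lem:rigid}
Fix $s_0\in(0,1)$. Consider a sequence of pairs of random vectors $A,B\in\F_2^n$, with $n\to\infty$. Suppose that $H(A),H(B)\ge n-o(n)$, and that for $s_0$-random sets $S,T$,
\[
H(A_S,B_T)\le(2s_0-s_0^2)n+o(n).
\]
Then there are a sparse sample $W$, and a permutation $\sigma$ and a vector $\gamma$ determined by $W$, such that $B+A\circ\sigma+\gamma$ has expected weight $o(n)$.
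\end{lemma}

The proof uses two known devices. One is conditioning on a few random coordinates, as in~\cite{M}. The other, in Step~3, is a version of the theorem of Friedgut, Kalai and Naor~\cite{FKN}; compare also~\cite{ADFS}.

\begin{proof}
\emph{Step 1: passing to single coordinates.}
For $s$-random $S$ and $t$-random $T$, put
\[
d_n(s,t)=H(A_S,B_T)/n-(s+t-st).
\]
These functions are uniformly Lipschitz and concave in each variable. Any subsequential limit is nonnegative at the four corners of $[0,1]^2$, and hence everywhere. It vanishes at the interior point $(s_0,s_0)$, so it vanishes identically. Thus $\max|d_n|\le\eta$ for some positive $\eta=o(1)$.

Take $t=\sqrt\eta$ and $W_0=(T,B_T)$. Then $H(A|W_0),H(B|W_0)\ge n-o(n)$. By Lemma~\ref{lem:shearer}, for $s$-random $S$,
\begin{equation}\label{eq:pin}
\sum_iH(B_i|A_S,W_0)\le\frac{H(B_T|A_S)}t\le(1-s)n+o(n).
\end{equation}

\emph{Step 2: additivity.}
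Fix an integer $k\ge3$ and let $s=1/k$. For a set $S$ define
\[
u_i(S)=\E[(-1)^{B_i}\mid A_S,W_0],\qquad g_i(S)=(-1)^{B_i}u_i(S).
\]
These are functions of $\omega=(A,B,W_0)$. In what follows, unconditional expectations and probabilities also average over a uniform $i\in[n]$ and over the random sets.

The function $\psi(x)=1-h((1+x)/2)$ is a power series in $x^2$ with no constant term, whose coefficients are positive and sum to $1$. So $\psi(x)\le x^2$ on $[-1,1]$, with equality only at $0,\pm1$. By (\ref{eq:pin}),
\begin{equation}\label{eq:psi}
\E\,u_i(S)^2\ge\E\,\psi(u_i(S))\ge s-o(1).
\end{equation}

Fix disjoint sets $S_1,S_2$. For $r=1,2$, use independent randomness to draw $B^{(r)}$ from the conditional law of $B$ given $(A_{S_r},W_0)$. Each $B^{(r)}$ has entropy $n-o(n)$ given $W_0$, and
\[
I(B^{(1)};B^{(2)}|W_0)\le I(A_{S_1};A_{S_2}|W_0)\le n-H(A|W_0)=o(n).
\]
Hence $H(B^{(1)}+B^{(2)})\ge n-o(n)$, and so the average bias of the coordinates of this sum is $o(1)$. That is, $\E\,u_i(S_1)u_i(S_2)=o(1)$, uniformly in $S_1,S_2$.

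Now let $S_1,\dots,S_k$ be a uniformly random ordered partition of $[n]$. Since $\E\,g_i(S)=\E\,u_i(S)^2$, we get
\[
\E\Big(1-\sum_rg_i(S_r)\Big)^2=1-k\,\E\,u_i(S)^2+o(1).
\]
By (\ref{eq:psi}) both sides are $o(1)$, and the two inequalities in (\ref{eq:psi}) are tight up to $o(1)$. So with probability $1-o(1)$, the number $u_i(S)$ is within $o(1)$ of $\{0,\pm1\}$. Given $(A_S,W_0)$, the sign of $u_i(S)$ differs from $(-1)^{B_i}$ with probability $(1-|u_i(S)|)/2$. Therefore, with probability $1-o(1)$, the number $g_i(S)$ is within $o(1)$ of $\{0,1\}$.

\emph{Step 3: one coordinate decides.}
Fix $(i,\omega)$. Expand $g=g_i$ in the orthonormal basis of products of the functions $\chi_j(S)=(1_{j\in S}-s)/\sqrt{s(1-s)}$. As $\chi_j(S_1)\chi_j(S_2)$ has mean $-1/(k-1)$, the mean of $(1-\sum_rg(S_r))^2$ over partitions is
\[
(1-k\hat g(\emptyset))^2+k\sum_{Q\ne\emptyset}\left(1-\Big(\frac{-1}{k-1}\Big)^{|Q|-1}\right)\hat g(Q)^2 .
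\]
The factor in the sum is at least $3/4$ when $|Q|\ge2$. Hence, outside a set of pairs $(i,\omega)$ of probability $o(1)$, the function $g$ is within $o(1)$ in $L_2$ both of a $\{0,1\}$-valued function and of a function $s+\sum_jc_j\chi_j$. The latter has bounded fourth moment, so the two are also within $o(1)$ in $L_3$. Comparing their second and third central moments, and using $s\ne1/2$, gives
\[
\sum_jc_j^2=s(1-s)+o(1),\qquad \sum_jc_j^3=(s(1-s))^{3/2}+o(1).
\]
Thus $\max_jc_j=\sqrt{s(1-s)}+o(1)$. We obtain an index $j(i)$, depending on $\omega$, with
\begin{equation}\label{eq:dictator}
\E\big(g_i(S)-1_{j(i)\in S}\big)^2=o(1).
\end{equation}

\emph{Step 4: the indices $j(i)$ are spread out.}
Fix $K\ge2$. Let $Q=Q(\omega)$ be the set of indices with at least $K$ preimages under $i\mapsto j(i)$, so that $|Q|\le n/K$. Obtain $S'$ from $S$ by redrawing the membership of each element of $Q$. Then $(\omega,S')$ has the same law as $(\omega,S)$. Given $(W_0,S)$, the data $(A_S,S',A_{S'})$ have entropy at most $n(s+h(1/K)+1/K)$.

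From these data predict $B_i$, using the sign of $u_i(S)$ or $u_i(S')$, whenever one of them exceeds $1/2$ in absolute value. By (\ref{eq:dictator}), the expected number of wrong predictions is $o(n)$, and the expected number of predictions is
\[
n\Pr(j(i)\in S\cup S')+o(n)=n\big(s+s(1-s)\Pr(j(i)\in Q)\big)+o(n).
\]
Since $H(B|W_0,S)\ge n-o(n)$, this number exceeds the entropy of the data by at most $o(n)$. So
\[
s(1-s)\Pr(j(i)\in Q)\le h(1/K)+1/K+o(1).
\]
Now let $O$ be any set depending on $(\omega,S)$ with $\E|O|=o(n)$. Then $\Pr(j(i)\in O)\le K\E|O|/n+\Pr(j(i)\in Q)$. As $K$ is arbitrary,
\begin{equation}\label{eq:spread}
\Pr(j(i)\in O)=o(1).
\end{equation}

\emph{Step 5: finding the permutation.}
Put $W=(W_0,S,A_S)$ and $z_j=\E[(-1)^{A_j}|W]$. We have $\E\sum_{j\notin S}\psi(z_j)\le n-H(A|W_0)=o(n)$. Apply (\ref{eq:spread}) to the set of $j\notin S$ for which $|z_j|$ exceeds a threshold tending slowly to $0$. Also, given $(i,\omega)$, the set $S\cup\{j(i)\}$ has the law of $S$ conditioned on an event of probability $s$, so (\ref{eq:dictator}) applies to it. Thus with probability $1-s-o(1)$, the index $j=j(i)$ satisfies
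\[
j\notin S,\qquad z_j=o(1),\qquad u_i(S)=o(1),\qquad |u_i(S\cup\{j\})|=1-o(1).
\]

Fix such $i$, $j$ and the value of $W$. Write $\E[(-1)^{B_i}|W,A_j]=x+y(-1)^{A_j}$. Then $x+yz_j=u_i(S)$ gives $x=o(1)$, and hence $|y|=1-o(1)$. So $\E[(-1)^{B_i+A_j}|W]=xz_j+y$ has absolute value $1-o(1)$.

Choose $\sigma(i)$ and $\gamma_i$, as functions of $W$, to maximize $\Pr(B_i=A_{\sigma(i)}+\gamma_i\mid W)$. We have shown that $B+A\circ\sigma+\gamma$ has expected weight at most $sn+o(n)$. Now let $k\to\infty$ sufficiently slowly. Then $W$ is a sparse sample and this weight is $o(n)$. Finally,
\[
n-o(n)\le H(B|W)\le\E|\sigma([n])|+o(n).
\]
So $\sigma$ becomes a permutation after an expected $o(n)$ changes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}\label{sec:proof}

\begin{proof}[Proof of (a)]
Take an exact solution on $[n_0]$. Under $P^*$, the type is that of a uniform point of $[n_0]$, and $(a,b)$ is uniform among the pairs allowed for that type. By (\ref{eq:label}), $P^*$ is balanced.

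Given the types of $X^n$, use a fixed rule to pack into $[n]$ as many disjoint type-preserving copies of the solution as possible. The expected number of uncovered positions is $o(n)$. Let $U$ consist of all the types, the uncovered letters, and the bits $B^j_i+A^j_{\sigma_j(i)}$ for covered $i$. By (\ref{eq:loop}), such a bit is $0$ if $\tau_i\in\Theta_j$. Given the types, the remaining such bits are uniform and independent of $A$. So given $U$, the covered part of $A$ is uniform, and that of $B$ is a permutation of it plus a known vector. This proves the assertions about $A$ and $B$.

It remains to bound the contribution of one copy to $I(X^n;Z^n|U)$. Form a graph on $J\times[n_0]$ by joining $(j,\sigma_j(i))$ to $(j',i)$ for each edge $(j,j')\in E$ and each $i$. This is an $n_0$-fold cover of the port graph. Keep an edge if the corresponding bit $B^j_i+A^{j'}_i$ is shown. Mark the vertex $(j,i)$ if $A^j_i$ or its copy in $B$ is shown. The rank of the linear forms in $A$ that are shown is $|J|n_0$ minus the number of components with no marked vertex. The contribution we want is the expected rank.

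Let $Q$ be a light connected subgraph of the port graph, possibly a single vertex, and let $\pi_Q$ be the probability that it is a component of $(J,M)$. By separation and (\ref{eq:rel}), it lifts to $n_0$ disjoint copies. Consider an edge $e\notin Q$ that meets $Q$. Each copy meets exactly one lift of $e$, except that it may meet two if $e$ has both ends in $Q$ and $Q\cup\{e\}$ is heavy. So each copy is a component with probability at least
\[
\pi_Q-\sum_ep_{Q\cup\{e\}},
\]
where the sum is over these exceptional edges.

At most one port of $Q$ has several labels. Therefore, by (\ref{eq:label}), the probability that a copy has no marked vertex, averaged over the copies, is
\[
\prod_{j\in Q}\sum_{\ell\in L_j}\nu_\ell(1-s_\ell)^2=\E\Big(1-\max_{j\in Q}\mu_j\Big).
\]
On the other hand, $|J|-v_m(P^*)=\sum_Q\pi_Q\,\E(1-\max_{j\in Q}\mu_j)$, summed over all connected subgraphs. The heavy ones contribute at most $\sum_{M\text{ heavy}}p_M$. Each heavy set arises as $Q\cup\{e\}$ at most $|E|$ times. Hence the expected number of unmarked components is at least $n_0(|J|-v_m(P^*)-\rho_m)$, as required.
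\end{proof}

\begin{proof}[Proof of (b)]
Suppose that for each admissible $m$ there is a balanced $P_m$ with $\varphi_m(P_m)\ge f_m(P_m)$. Choose $(U,X^n)$ with $n\ge m$, with letter distribution within $4^{-m}$ of $P_m$, and with $\Psi\ge f_m(P_m)-4^{-m}$. We let $m\to\infty$ and construct an approximate solution. Below, $\nu_\ell$, $r$ and $v_m$ refer to $P_m$.

Put $V=(U,\tau)$. For $\ell\in L_j$, let $A[\ell]$ be the part of $A^j$ at the positions with $\alpha_j(\tau_i)=\ell$, and let $B[\ell]$ be the part of $B^j$ at the positions with $\beta_j(\tau_i)=\ell$. Both have expected length $(\nu_\ell+O(4^{-m}))n$. For $e=(j,j')$ put $C[e]=B^j+A^{j'}$. We extend this notation to sets of labels and of edges. Identify a relation $R$ with its cycle, and fix an edge $e_R$ of it. Define the nonnegative quantities
\begin{align*}
\Delta&=2|J|n-H(A|V)-H(B|V),\\
\delta_\ell&=H(A[\ell]\mid B[\ell],V)+H(B[\ell]\mid A[\ell],V),\qquad \delta=\textstyle\sum_\ell\delta_\ell,\\
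\zeta_R&=H(C[e_R]\mid C[R\setminus\{e_R\}],V).
\end{align*}

Let $G$ be the entropy of the bits shown in $Z^n$, given $V$ and the erasure pattern. Then $I(X^n;Z^n|U)=H(\tau|U)+G$, and
\[
H(A|U)+H(B|U)\le2|J|n-\Delta+2H(\tau|U).
\]
So the assumption on $\Psi$ gives
\begin{equation}\label{eq:upper}
G+\Delta/4\le nv_m+o(2^{-m})n.
\end{equation}
In the other direction, apply Lemma~\ref{lem:shearer} to each of the vectors $A[\ell]$, $B[\ell]$, $C[e]$ in turn. This yields
\begin{equation}\label{eq:average}
G\ge\E\,H(F,F',M),\quad\text{where }H(F,F',M)=H(A[F],B[F'],C[M]\mid V).
\end{equation}

\emph{Isolating the terms.}
We bound each term of (\ref{eq:average}) from below, omitting errors $O(4^{-m})n$. The term with $F=F'=M=\emptyset$ equals $nr=0$.

\begin{enumerate}
\item[(i)] Always $H(F,F',M)\ge nr-\Delta-2\delta$. To see this, take a maximal forest $M_0\subseteq M$, and root each component at a port with the largest $\mu_j$. Suppose that we know $C[M_0]$, and $A^j$ for every root $j$. Moving out from the roots, we learn one of $A^j,B^j$ at each port, and then the other at an entropy cost of at most $\sum_{\ell\in L_j}\delta_\ell$. So these $|J|n$ bits have entropy at least $|J|n-\Delta-\delta$ given $V$. Those of them that lie in $C[M_0]$ or $A[F\cup F']$ number $nr$ in expectation. Replacing $A[F']$ by $B[F']$ costs at most another $\delta$.

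When $F=F'=\emptyset$ and $M=R$, we can take $M_0=R\setminus\{e_R\}$ and add $\zeta_R$ to the bound.

\item[(ii)] We have $H(F,F,\emptyset)\ge nr-\Delta$. When $F=\{\ell\}$ we can add $\delta_\ell/2$, because
\[
2H(A[\ell],B[\ell]\mid V)=H(A[\ell]\mid V)+H(B[\ell]\mid V)+\delta_\ell .
\]

\item[(iii)] If $F\ne F'$, then $H(F,F',\emptyset)\ge nr-\Delta-\sum\delta_\ell$, where the sum is over the elements of $F\triangle F'$ other than the largest. Indeed, if the largest lies in $F$, replace $B[\ell]$ by $A[\ell]$ for each $\ell\in F'\setminus F$. The other case is symmetric.
\end{enumerate}

Use (i) when $M\ne\emptyset$, and (ii) or (iii) otherwise. Note that $\Pr(M\ne\emptyset)=o(1)$. The probability that $F,F',M$ are not all empty is at most $2/99+o(1)$. The loss of $\delta_\ell$ in (iii) occurs with probability at most $2s_\ell\sum_{\ell'>\ell}2s_{\ell'}\le4s_\ell^2/99$. The gain of $\delta_\ell/2$ in (ii) occurs with probability at least $s_\ell^2/2$. The gain of $\zeta_R$ occurs with probability at least $2^{-m-1}$, since $p_R=2^{-m}$. So for large $m$,
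\[
G\ge nv_m-\frac\Delta8+\frac18\sum_\ell s_\ell^2\delta_\ell+2^{-m-1}\sum_R\zeta_R-O(4^{-m})n .
\]
Comparing with (\ref{eq:upper}), we conclude that $\Delta$, $\delta$ and all $\zeta_R$ are $o(n)$.

\emph{Finding the permutations.}
Let $G_\ell$ be the entropy of the shown bits of $(A[\ell],B[\ell])$, given $V$ and the pattern. We have
\[
\sum_\ell H(A[\ell],B[\ell]\mid V)-H(A,B\mid V)\le\Delta+\delta .
\]
The left side is a sum of mutual informations, so it does not increase when bits are deleted. With (\ref{eq:upper}), this gives
\[
\sum_\ell G_\ell\le G+o(n)\le n\sum_\ell(2s_\ell-s_\ell^2)\nu_\ell+o(n).
\]
By Lemma~\ref{lem:shearer}, the quantities
\[
\xi_\ell=G_\ell-s_\ell(1-s_\ell)\big(H(A[\ell]|V)+H(B[\ell]|V)\big)-s_\ell^2H(A[\ell],B[\ell]|V)
\]
are nonnegative, and the last bound shows that they are $o(n)$.

Each of $\Delta,\delta_\ell,\zeta_R,\xi_\ell$ is an average of nonnegative quantities over the values of $V$. Condition on a value at which all of them are $o(n)$. The types are now fixed, and the lengths of $A[\ell]$ and $B[\ell]$ differ by at most $\Delta+\delta=o(n)$. Delete $o(n)$ coordinates to equalize these lengths, and pass to a subsequence along which each length divided by $n$ converges. Lemma~\ref{lem:rigid} applies to each label for which the limit is positive. The other labels cover only $o(n)$ positions.

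Combine the resulting bijections and extend them arbitrarily. We obtain a sparse sample $W$, and permutations $\sigma_j$ of $[n]$ and vectors $\gamma_j$ determined by $W$. Condition (\ref{eq:label}) fails at only $o(n)$ positions, and
\begin{equation}\label{eq:copy}
B^j+A^j\circ\sigma_j+\gamma_j\ \text{ has expected weight }o(n).
\end{equation}
Moreover $H(A|W)\ge|J|n-o(n)$.

\emph{Checking the other two conditions.}
Consider the linear forms $A^j_i+A^j_{\sigma_j(i)}$ with $\tau_i\in\Theta_j$. At these positions $A^j_i=B^j_i$, so by (\ref{eq:copy}) the forms have joint entropy $o(n)$ given $W$. Hence their expected rank is $o(n)$. The rank is at least half the number of positions at which (\ref{eq:loop}) fails for $j$.

Finally let $R=(j_1,\dots,j_k)$ be a relation, and consider the vectors $A^{j_r}\circ\sigma_{j_r}+A^{j_{r+1}}$, with $r$ taken modulo $k$. By (\ref{eq:copy}), their joint entropy given $W$ is at most $H(C[R])+o(n)\le(k-1)n+o(n)$. Their rank is $kn$ minus the number of cycles of $\sigma_{j_1}\cdots\sigma_{j_k}$. So this permutation has $n-o(n)$ cycles in expectation, and hence $n-o(n)$ fixed points in expectation.

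Some value of $W$ therefore gives an assignment that is correct at $n-o(n)$ points. This contradicts the hypothesis of (b).
\end{proof}

\section{Capacity of three-user channels}\label{sec:capacity}

In this section the system is the one that Lemma~\ref{lem:system} assigns to a Turing machine. If the machine halts, $P^*$ is the distribution from Theorem~\ref{thm:structure}(a).

\subsection{Rewarding the input letters}

Theorem~\ref{thm:structure} concerns one letter distribution at a time, whereas a capacity is a maximum over all of them. We separate the distributions by adding a linear reward $\langle c,P\rangle=\sum_xc(x)P(x)$. Throughout, $m$ is admissible, $c:\mathcal X\to\mathbb Q_{\ge0}$, and $N\ge8\max c+8\log|\mathcal X|$ is an integer.

\begin{lemma}\label{lem:search}
Let $\kappa_m$ be continuous concave functions of $P$, computable uniformly in the machine and $m$. Suppose that real numbers $\Gamma(m,c,N)$ satisfy
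\begin{equation}\label{eq:G1}
\Gamma(m,c,N)\le\max_P\big(\varphi_m(P)+\kappa_m(P)+\langle c,P\rangle\big)+h\Big(\frac{4\max c}N\Big),
\end{equation}
and, whenever the machine halts,
\begin{equation}\label{eq:G2}
\Gamma(m,c,N)\ge f_m(P^*)+\kappa_m(P^*)+\langle c,P^*\rangle .
\end{equation}
Then no algorithm approximates $\Gamma(m,c,N)$ to any given accuracy from the machine and $(m,c,N)$.
\end{lemma}

\begin{proof}
Call $m$, together with a finite list of pairs $(c_t,N_t)$, a \emph{certificate} if every balanced $P$ satisfies
\begin{equation}\label{eq:cert}
\Gamma(m,c_t,N_t)<f_m(P)+\kappa_m(P)+\langle c_t,P\rangle
\end{equation}
for some $t$. By (\ref{eq:G2}), a halting machine has no certificate.

Suppose that the machine does not halt. Take $m$ from Theorem~\ref{thm:structure}(b), and let $P$ be balanced. The function $\varphi_m+\kappa_m$ is concave and upper semicontinuous, so it is the infimum of its affine majorants. Hence for some real vector $c$,
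\[
\max_{P'}\big(\varphi_m(P')+\kappa_m(P')+\langle c,P'\rangle\big)<f_m(P)+\kappa_m(P)+\langle c,P\rangle .
\]
After a small perturbation and the addition of a constant, $c$ is rational and nonnegative. By (\ref{eq:G1}), inequality (\ref{eq:cert}) holds at $P$ for this $c$ and a large $N$, and so it holds near $P$. The balanced distributions form a compact set, so a certificate exists.

If $\Gamma$ could be approximated, then being a certificate would mean that a computable continuous function is strictly positive on a rational polytope. This can be confirmed in finite time whenever it is true. We could then enumerate the machines that do not halt, which is impossible.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:BC} and~\ref{thm:IC}}

\begin{proof}[Proof of Theorem~\ref{thm:BC}]
The input is $(x,d)$, where $x=(\tau,a,b)\in\mathcal X$ and $d\in\F_2^N$. The outputs are
\[
Y_1=(a,d),\qquad Y_2=(b,d),\qquad Y_3=(Z,d',d'').
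\]
Here $Z$ is generated from $x$ as in Section~\ref{sec:structure}. Independently, $d'$ shows $d$ with probability $3/4$, and $d''$ shows $d$ with probability $4c(x)/N$. We apply Lemma~\ref{lem:search} with
\[
\Gamma(m,c,N)=\max(R_0+R_1/2)-3N/4,\qquad \kappa_m(P)=I_P(X;Z).
\]

To prove (\ref{eq:G1}), take a sequence of codes whose error probability tends to $0$. Let $M_0$ be the common message, let $D,D',D''$ be the blocks of symbols $d,d',d''$, and let $P$ be the letter distribution of $X^n$. Put $U=(M_0,D)$. By Fano's inequality,
\begin{align*}
nR_0&\le I(M_0;Z^n,D')+H(D''|D')+o(n),\\
nR_1&\le H(D|M_0)+\tfrac12\big(H(A|U)+H(B|U)\big)+o(n).
\end{align*}
Given $D'$, the block $D''$ is determined by its erasure pattern and the symbols that it shows and $D'$ does not. Hence
\[
H(D''|D')\le n\,h(4\max c/N)+n\langle c,P\rangle .
\]
By Lemma~\ref{lem:shearer}, $I(D;D'|M_0)\ge\frac34H(D|M_0)$. Therefore
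\begin{align*}
I(M_0;Z^n,D')&=I(U;Z^n,D')-I(D;Z^n,D'|M_0)\\
&\le I(U;Z^n)+\tfrac34Nn-\tfrac34H(D|M_0).
\end{align*}
Finally $I(U;Z^n)\le n\kappa_m(P)-I(X^n;Z^n|U)$. When these bounds are added, the coefficient of $H(D|M_0)$ is $\frac12-\frac34<0$. So
\[
R_0+\frac{R_1}2-\frac{3N}4\le\Psi(U,X^n)+\kappa_m(P)+\langle c,P\rangle+h\Big(\frac{4\max c}N\Big)+o(1),
\]
which gives (\ref{eq:G1}).

To prove (\ref{eq:G2}), take $(U,X^n)$ from Theorem~\ref{thm:structure}(a), and let $D$ be uniform and independent of it. Apply (\ref{eq:super}) to blocks of length $n$, with auxiliary variable $(U,D)$ and rates
\[
R_0=\frac{I(U;Z^n)}n+\frac{3N}4+\langle c,P^*\rangle,\qquad R_1=\frac{H(A|U)}n .
\]
The first condition holds because the third receiver sees on average $3N/4+\langle c,P^*\rangle$ bits of $D$ per letter. The second holds with equality. The third reads $R_0+R_1\le N+|J|$, and it holds because $R_0\le N$ by the choice of $N$. The letters of $X^n$ are independent, so $I(U;Z^n)\ge n(\kappa_m(P^*)-v_m(P^*)-\rho_m)$. Letting $n\to\infty$ gives (\ref{eq:G2}).
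\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IC}]
Identify the alphabet $\mathcal Z$ of $Z$ with a cyclic group. The three inputs are $(x,d)\in\mathcal X\times\F_2^N$, $x_2\in\mathcal Z$ and $x_3\in\F_2^J$. The outputs are
\[
Y_1=(a,d''),\qquad Y_2=x_2+Z,\qquad Y_3=(b,\ x_3+a),
\]
where $d''$ shows $d$ with probability $c(x)/N$. Let $\Gamma(m,c,N)$ be the sum capacity minus $\log|\mathcal Z|+3|J|/2$. Let $\kappa_m(P)=-H_P(Z|X)$, which is linear in $P$.

For independent input blocks, the three mutual informations in (\ref{eq:ahlswede}) are at most
\[
H(A)+n\langle c,P\rangle+n\,h(\max c/N),\qquad n\log|\mathcal Z|-H(Z^n),\qquad |J|n-H(A|B),
\]
respectively. Now $H(Z^n)=I(X^n;Z^n)-n\kappa_m(P)$, and
\[
H(A)-H(A|B)\le\frac{H(A)+H(B)}2\le\frac{|J|n}2+\frac{H(A)+H(B)}4 .
\]
This gives (\ref{eq:G1}), with a constant $U$.

If $D$ and the inputs of the other two senders are uniform and independent of $X^n$, then the three mutual informations are at least the displayed expressions without the term $n\,h(\max c/N)$. Apply this to the law of $X^n$ given each value of the variable $U$ in Theorem~\ref{thm:structure}(a), and average over $U$. Letting $n\to\infty$ gives (\ref{eq:G2}). Lemma~\ref{lem:search} completes the proof.
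\end{proof}

\begin{remark}
The search in Lemma~\ref{lem:search} uses only upper bounds on $\Gamma$. So, for either problem, every algorithmically generated family of valid upper bounds stays a positive distance above the true value for some channel.
\end{remark}

\begin{remark}
The alphabets of our channels grow with the machine, so the theorems say nothing about alphabets of a fixed size. They also leave open the two-receiver broadcast channel with private messages and the two-user interference channel. Our construction spends two receivers on making $A$ and $B$ nearly uniform, and needs a third to test the relation between them.
\end{remark}

\end{document}
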